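# The degeneration conjecture for ℤ/2-graded dg categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hodge-to-de Rham spectral sequence degenerates for every smooth and proper ℤ/2-graded dg category over a field of characteristic zero. This is the ℤ/2-graded case of the Kontsevich–Soibelman conjecture; the ℤ-graded case is a theorem of Kaledin. More generally, over any graded-commutative ℚ-algebra, the Hochschild homology of a compact noncommutative motive is projective and has trivial circle action. As an application, localizing motives over an $E_\infty$-ring with nonzero rationalization are never compactly generated.

## 1. Introduction

Let $k$ be a field of characteristic zero and $\mathcal A$ a ℤ/2-graded dg category over $k$. Let $C(\mathcal A)$ be its ℤ/2-graded Hochschild complex, with differential $b$ and Connes operator $B$. For an even variable $u$, put
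$$HC^-(\mathcal A)=H_*\big(C(\mathcal A)[[u]],\,b+uB\big),\qquad HP(\mathcal A)=HC^-(\mathcal A)[u^{-1}].$$
If $\mathcal A$ is smooth and proper, then $\dim_{k((u))}HP(\mathcal A)\le \dim_k HH(\mathcal A)<\infty$. The degeneration conjecture asserts equality; see [KS, Conjecture 9.1.2] and, for the ℤ/2-graded formulation, [KKP, §2.2.4]. It is the statement that makes $HC^-(\mathcal A)$ a vector bundle on the formal disc, as a noncommutative Hodge structure requires.

### Previous results

- Kaledin [K1, K2] proved the conjecture for **ℤ-graded** categories, following the method of Deligne and Illusie.
- Mathew [M] gave a proof through topological Hochschild homology and treated families over **connective** rational $E_\infty$-rings. Ramzi [R, Theorem 2.1] observed that this extends to all compact motives over such rings.
- In the ℤ/2-graded setting, degeneration is known in geometric cases. These include matrix factorizations (Barannikov–Kontsevich; see [Sa, OV] together with [E1]), many equivariant Landau–Ginzburg models [HLP], and Fukaya categories under additional hypotheses (see [AFOOO, Theorem 1.17]).

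The arguments of Kaledin and Mathew use degree bounds or connectivity, which a periodic base does not have. Kaledin, Konovalov and Magidson report an unsuccessful attempt at the ℤ/2-graded case [KKM, Introduction]. Chen recently proved that the connection on $HP(\mathcal A)$ is regular singular with quasi-unipotent monodromy. Degeneration still appears there as a hypothesis [Ch, Conjecture 6.9].

### New results

**Theorem A.** *Let $\mathcal A$ be a smooth and proper ℤ/2-graded dg category over a field $k$ of characteristic zero. Then $HC^-(\mathcal A)\cong HH(\mathcal A)[[u]]$ as ℤ/2-graded $k[[u]]$-modules. In particular, the degeneration conjecture holds for $\mathcal A$.*

By a *graded algebra* we mean a ℤ-graded, graded-commutative algebra with zero differential, regarded as an $E_\infty$-ring. It may be nonzero in arbitrarily positive and negative degrees. We write $\mathbb T$ for the circle group. A $\mathbb T$-action on a $\Lambda$-module is *trivial* if the corresponding functor $B\mathbb T\to\mathrm{Mod}_\Lambda$ is equivalent to a constant one.

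**Theorem B.** *Let $\Lambda$ be a graded ℚ-algebra. Let $X$ be a smooth and proper $\Lambda$-linear category or, more generally, a dualizable (equivalently, compact) localizing motive over $\Lambda$. Then $\pi_*HH(X/\Lambda)$ is a finitely generated projective graded $\Lambda$-module, and the $\mathbb T$-action on $HH(X/\Lambda)$ is trivial.*

This covers ℤ/2$m$-gradings, and families of ℤ/2-graded categories over singular, nonreduced or supercommutative affine bases.

The next corollary concerns the bivariant theories of Jones and Kassel [JK], taken relative to $\Lambda$.

**Corollary C.** *Let $X,Y$ be dualizable motives over a graded ℚ-algebra.*

1. *The sequences $0\to HC^{m-2}(X,Y)\xrightarrow{S}HC^m(X,Y)\to HH^m(X,Y)\to0$ are exact.*
2. *A morphism $X\to\Sigma^mY$ has classes in $HH^m(X,Y)$, $HC^m(X,Y)$ and $HP^m(X,Y)$. If one of them vanishes, all three do.*

**Corollary D.** *If $R$ is an $E_\infty$-ring with $R\otimes\mathbb Q\ne0$, then the category of localizing motives over $R$ is not compactly generated.*

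Efimov [E2] proved this for $R=\mathbb Q[x]$. Ramzi [R] proved it for connective $R$, even with only an $E_2$-structure, and left the nonconnective case open. Corollary D applies, for example, to $KU$ and to Morava $E$-theories.

### The method

In the work of Tabuada [Ta], Hochschild and cyclic homology are realizations of noncommutative motives, their pairings come from morphisms of motives, and compactness of a motive allows passage through filtered colimits.

Our argument also involves a pairing, the evaluation pairing of a motive with its dual. The cyclotomic Frobenius is a map between two realizations, so it preserves this pairing. It is therefore split injective (Lemma 4.1), which bounds periodic cyclic homology from below in characteristic $p$. This is a one-sided version of a duality argument in [AMN, M].

To evaluate the bound we spread out over the sphere spectrum, as [M, KKM] do over connective bases. The new ingredient is the choice of base. We lift $\mathbb Q[\beta^{\pm1}]$, with $|\beta|=2$, to the **free** $E_\infty$-ring on an invertible class of degree 2. This ring is neither connective nor flat over the sphere, but we never need its homotopy groups. We use only that maps out of it are detected on even homotopy groups. This makes Frobenius factor through relative Hochschild homology (Lemma 4.3 and Proposition 4.4). A factorization of this kind over $\mathbb S[z]$ is used in [BMS, §11].

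## 2. Motives and realizations

We work with ∞-categories and homological gradings. Tensor products of module spectra are derived, and $\beta$ always has degree 2. Free modules may have generators in any degrees.

For an $E_\infty$-ring $R$, let $\mathrm{Cat}_R=\mathrm{Mod}_{\mathrm{Perf}(R)}(\mathrm{Cat}^{\mathrm{perf}})$. A smooth and proper $R$-linear category is a dualizable object of $\mathrm{Cat}_R$. Let $\mathrm{Cat}_R\to \mathrm{Mot}_R$ be the universal localizing invariant that preserves filtered colimits. It is symmetric monoidal, and is also universal among symmetric monoidal such invariants [BGT, CT, HSS].

We use the following standard facts.

**(F1)** A cyclotomic spectrum is a spectrum $M$ with $\mathbb T$-action and equivariant maps $\varphi_p:M\to M^{tC_p}$ for all primes $p$. The target carries the residual action of $\mathbb T/C_p\cong\mathbb T$. Cyclotomic spectra form a presentably symmetric monoidal stable category $\mathrm{CycSp}$, with colimits and tensor products computed on underlying spectra. Each $\varphi_p$ is a lax symmetric monoidal transformation [NS, §§I.3, II.1, IV.2].

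**(F2)** $THH$ is a symmetric monoidal localizing invariant $\mathrm{Cat}_R\to\mathrm{Mod}_{THH(R)}(\mathrm{CycSp})$ that preserves filtered colimits and is compatible with base change; see [AMN, §3] and [M, §2]. It therefore extends to a symmetric monoidal colimit-preserving functor on $\mathrm{Mot}_R$. For a map $R\to\Lambda$ there is an equivariant equivalence
$$HH(X_\Lambda/\Lambda)\simeq THH(X)\otimes_{THH(R)}\Lambda .$$
Here $\Lambda$ has trivial action, and we use the augmentation $THH(R)\to R$.

**(F3)** If $E$ is an $E_\infty$-ring with $\mathbb T$-action, restriction along $R\to THH(R)$ identifies equivariant $E_\infty$-maps $THH(R)\to E$ with $E_\infty$-maps $R\to E$. This is the theorem of McClure, Schwänzl and Vogt; see [NS, §IV.2].

**(F4)** The *Tate-valued Frobenius* is the natural $E_\infty$-map
$$\mathrm{Fr}_R:R\xrightarrow{\ \Delta_R\ }(R^{\otimes p})^{tC_p}\longrightarrow R^{tC_p},$$
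the Tate diagonal followed by multiplication. It agrees with the composite $R\to THH(R)\xrightarrow{\varphi_p}THH(R)^{tC_p}\to R^{tC_p}$ [NS, §§IV.1–IV.2].

**(F5)** Every étale $\pi_0R$-algebra lifts to an étale $E_\infty$-$R$-algebra $R'$. For every $E_\infty$-$R$-algebra $C$, the space of $R$-algebra maps $R'\to C$ is the discrete set of $\pi_0R$-algebra maps $\pi_0R'\to\pi_0C$ [HA, Theorem 7.5.0.6, Corollary 7.5.4.6].

We also need spreading out. For categories this is essentially a theorem of Toën [To]; see also [KKM, §3].

**Proposition 2.1.** *Let $\Lambda$ be an $E_\infty$-ring. Every dualizable object of $\mathrm{Cat}_\Lambda$, or of $\mathrm{Mot}_\Lambda$, is the base change of a dualizable object over a compact $E_\infty$-ring $R$ with a map $R\to\Lambda$.*

*Proof.* Write $\Lambda=\operatorname{colim}R_i$ as a filtered colimit of compact $E_\infty$-rings.

The category $\mathrm{Cat}^{\mathrm{perf}}$ is compactly generated [BGT, Corollary 4.25] and has compact unit. If $\mathcal C$ is compact, then $\mathrm{Fun}^{\mathrm{ex}}(\mathcal C,-)$ preserves filtered colimits, as one checks on spaces of objects and of arrows. So compact objects are closed under tensor products.

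It follows that $\mathrm{Cat}_R$ is compactly generated by the objects $\mathrm{Perf}(R)\otimes\mathcal C$ with $\mathcal C$ compact. Its compact objects form a symmetric monoidal subcategory $\mathrm{Cat}_R^\omega$, which contains all dualizable objects because the unit is compact.

We have $\mathrm{Perf}(\Lambda)=\operatorname{colim}\mathrm{Perf}(R_j)$. Hence, for compact $\mathcal C,\mathcal D\in\mathrm{Cat}_{R_i}$,
$$\mathrm{Map}_\Lambda(\mathcal C_\Lambda,\mathcal D_\Lambda)=\mathrm{Map}_{R_i}(\mathcal C,\operatorname{colim}_j\mathcal D_{R_j})=\operatorname{colim}_j\mathrm{Map}_{R_j}(\mathcal C_{R_j},\mathcal D_{R_j}).$$
Thus $\operatorname{colim}\mathrm{Cat}^\omega_{R_i}\to\mathrm{Cat}^\omega_\Lambda$ is fully faithful. Its image contains the generators and is closed under finite colimits and retracts, so it is a symmetric monoidal equivalence. A duality is witnessed by two objects, two morphisms and two homotopies. It therefore descends to some $R_i$.

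For motives we quote two results. Efimov's rigidity theorem implies that compact and dualizable objects of $\mathrm{Mot}_R$ coincide [E2, Theorem 0.3]. The functor sending $R$ to the category of dualizable objects of $\mathrm{Mot}_R$ preserves filtered colimits [R, Corollary 1.3]. ∎

The last paragraph is not needed for Theorem A, nor for Theorem B in the case of categories.

By Proposition 2.1 and (F2), Theorem B follows from the next statement, applied to $THH$ of a descent of $X$. It is a nonconnective counterpart of Mathew's formality criterion [M].

**Theorem 2.2.** *Let $R$ be a compact $E_\infty$-ring, $T=THH(R)$, and $M$ a dualizable object of $\mathrm{Mod}_T(\mathrm{CycSp})$. Let $f:R\to\Lambda$ be an $E_\infty$-map to a graded ℚ-algebra, and put $H=M\otimes_T\Lambda$. Then $\pi_*H$ is finitely generated projective over $\Lambda$, and the $\mathbb T$-action on $H$ is trivial.*

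The underlying $T$-module of $M$ is dualizable. So $H$ and all other base changes of $M$ are perfect modules.

## 3. Circle actions

Let $\Lambda$ be a graded algebra and $H$ a $\Lambda$-module with $\mathbb T$-action. Let $t\in\pi_{-2}\mathbb Z^{h\mathbb T}$ be the Euler class of the standard character. Let $H^{(n)}$ be the limit of $H$ over the skeleton $\mathbb{CP}^{n-1}\subset B\mathbb T$.

Then $H^{(1)}=H$, $H^{h\mathbb T}=\lim_n H^{(n)}$ and $H^{t\mathbb T}=H^{h\mathbb T}[t^{-1}]$. There are natural cofibre sequences
$$\Sigma^{-2n}H^{h\mathbb T}\xrightarrow{\,t^n\,}H^{h\mathbb T}\to H^{(n)},\qquad H^{(n+1)}\to H^{(n)}\xrightarrow{\ \partial_n\ }\Sigma^{1-2n}H. \tag{1}$$
Since $\mathbb{CP}^{n-1}$ is a finite complex, $H^{(n)}$ and $\partial_n$ commute with base change in $\Lambda$.

**Lemma 3.1.** *If $\pi_*H$ is projective and every $\partial_n$ is zero on homotopy groups, then the action on $H$ is trivial.*

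*Proof.* The tower $\pi_*H^{(n)}$ has surjective transition maps, so $\pi_*H^{h\mathbb T}\to\pi_*H$ is surjective. The underlying module $H$ is a retract of a free module. Hence $H^{h\mathbb T}\to H$ has a $\Lambda$-linear section. Its adjoint is an equivariant map from $H$ with trivial action to $H$, whose underlying map is the identity. ∎

Suppose an $E_\infty$-ring $K$ has homotopy ring $\kappa[\beta^{\pm1}]$ with $\kappa$ a field. For a $K$-module $V$ we write
$$\dim_KV=\dim_\kappa\pi_0V+\dim_\kappa\pi_1V.$$

**For the rest of this section and in §4**, $\kappa$ is a field of characteristic $p>0$. We put
$$K=\kappa[\beta^{\pm1}],\qquad W=K^{t\mathbb T},\qquad u=\beta t,$$
with trivial action on $K$. Then $\pi_*K^{h\mathbb T}=\kappa[[u]][\beta^{\pm1}]$ and $\pi_*W=\kappa((u))[\beta^{\pm1}]$.

For a $K$-module $H$ with $\mathbb T$-action, the Tate construction is obtained by inverting the Euler class: $H^{tC_p}=H^{hC_p}[t^{-1}]$. So the map
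$$K^{h\mathbb T}=(K^{hC_p})^{h(\mathbb T/C_p)}\to(K^{tC_p})^{h(\mathbb T/C_p)}$$
inverts $t$. It gives an $E_\infty$-map
$$c:W\to K^{tC_p}$$
which is **equivariant for the trivial action on $W$** and the residual action on $K^{tC_p}$.

**Lemma 3.2.** *Let $H$ be a $K$-module with $\mathbb T$-action.*

1. *There is an equivalence of $W$-modules $H^{tC_p}\simeq H^{t\mathbb T}\oplus\Sigma^{-1}H^{t\mathbb T}$, whose first summand is included by the canonical map. In particular, $c$ is an isomorphism on even homotopy groups.*
2. *If $\dim_KH<\infty$, then $\dim_KH^{(n)}\ge n\dim_WH^{t\mathbb T}$ for all $n\ge 1$.*

*Proof.* (1) The Gysin sequence of the circle bundle $BC_p\to B\mathbb T$ identifies $H^{hC_p}$ with the cofibre of multiplication by $pt$ on $H^{h\mathbb T}$. Since $pt=0$ in $\pi_*K^{h\mathbb T}$, this cofibre splits. Now invert $t$.

(2) For $i=0,1$ put $V_i=\pi_iH^{h\mathbb T}$, a $\kappa[[u]]$-module. By the first sequence in (1), $V_i/u^nV_i$ embeds in $\pi_iH^{(n)}$. All the groups $\pi_jH^{(n)}$ are finite-dimensional, so $\lim^1$ vanishes and $V_i=\lim_n\pi_iH^{(n)}$.

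Thus $V_i$ is $u$-adically separated and $V_i/uV_i$ is finite-dimensional. Since $\kappa[[u]]$ is complete, $V_i$ is finitely generated. Therefore $\dim_\kappa V_i/u^nV_i\ge n\operatorname{rank}V_i$. Sum over $i=0,1$. ∎

## 4. A lower bound in characteristic $p$

### Frobenius preserves the evaluation pairing

Let $R\to\Lambda$ be any map of $E_\infty$-rings. Put $T=THH(R)$ and $E=\Lambda^{tC_p}$. Consider the equivariant $E_\infty$-map
$$\psi:T\xrightarrow{\varphi_p}T^{tC_p}\to R^{tC_p}\to E. \tag{2}$$

**Lemma 4.1.** *If $M\in\mathrm{Mod}_T(\mathrm{CycSp})$ is dualizable, then the $E$-module $M\otimes_{T,\psi}E$ is a retract of $(M\otimes_T\Lambda)^{tC_p}$.*

*Proof.* Define functors to $E$-modules by
$$\Phi(M)=M\otimes_{T,\psi}E,\qquad G(M)=(M\otimes_T\Lambda)^{tC_p}.$$
The first is symmetric monoidal. The second is lax symmetric monoidal, with $G(T)=E$.

By (F1), the maps $M\to M^{tC_p}\to G(M)$ form a lax symmetric monoidal transformation, whose value at $T$ is $\psi$. Extension of scalars gives a lax symmetric monoidal transformation $\alpha:\Phi\to G$.

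The evaluation map of $M$ gives a pairing
$$G(M)\otimes_EG(M^\vee)\to G(M\otimes_TM^\vee)\xrightarrow{G(\mathrm{ev})}E.$$
By naturality and monoidality of $\alpha$, its restriction along $\alpha_M\otimes\alpha_{M^\vee}$ is $\Phi(\mathrm{ev})$. The pairing $\Phi(\mathrm{ev})$ is perfect, because $\Phi$ is symmetric monoidal. Hence the composite
$$\Phi(M)\xrightarrow{\alpha_M}G(M)\to\mathrm{Hom}_E(G(M^\vee),E)\to\mathrm{Hom}_E(\Phi(M^\vee),E)$$
is an equivalence. ∎

### Frobenius kills nilpotent ideals

The next lemma is what allows us to treat nonreduced bases.

**Lemma 4.2.** *Let $\Lambda=K\oplus I$ be a graded $K$-algebra, where $I$ is a homogeneous ideal with $I^p=0$. Let $i:K\to\Lambda$ and $\varepsilon:\Lambda\to K$ be the inclusion and the projection. Then, as $E_\infty$-maps,*
$$\mathrm{Fr}_\Lambda\simeq i^{tC_p}\circ\mathrm{Fr}_K\circ\varepsilon .$$

*Proof.* It suffices to find a factorization $\mathrm{Fr}_\Lambda\simeq\theta\varepsilon$. Naturality then gives $\theta\simeq\theta\varepsilon i\simeq\mathrm{Fr}_\Lambda\circ i\simeq i^{tC_p}\circ\mathrm{Fr}_K$.

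We use filtered spectra $X^0\leftarrow X^1\leftarrow\cdots$ with Day convolution. The functors $X\mapsto X^0$ and $X\mapsto \mathrm{gr}\,X$ are symmetric monoidal.

Let $q_m$ be the localization onto objects that vanish in filtration $\ge m$. Explicitly, $(q_mX)^j=X^j/X^m$ for $j\le m$. Its kernel consists of the objects with $\mathrm{gr}^j=0$ for all $j<m$, and this is a tensor ideal. So $q_m$ induces a localization of commutative algebras.

The $I$-adic filtration makes $\Lambda$ a commutative algebra in filtered spectra that vanishes in filtration $\ge p$. Let $D$ be its $p$-th tensor power over the sphere, with the cyclic $C_p$-action. The multiplication $D\to\Lambda$ factors equivariantly through $q_pD$. We get equivariant $E_\infty$-maps
$$a:\Lambda^{\otimes p}=D^0\to D^0/D^p,\qquad \mu:D^0/D^p\to\Lambda,\qquad e:D^0/D^p\to D^0/D^1=K^{\otimes p}.$$
Here $\mu a$ is the multiplication and $ea=\varepsilon^{\otimes p}$.

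The fibre of $e$ has a finite filtration with quotients
$$\mathrm{gr}^jD=\bigoplus_{j_1+\dots+j_p=j}\mathrm{gr}^{j_1}\Lambda\otimes\dots\otimes\mathrm{gr}^{j_p}\Lambda,\qquad 0<j<p.$$
Since $p\nmid j$, the group $C_p$ permutes the summands freely. These quotients are therefore induced, and their Tate constructions vanish. So $e^{tC_p}$ is an equivalence.

By naturality of the Tate diagonal, $e^{tC_p}a^{tC_p}\Delta_\Lambda\simeq\Delta_K\varepsilon$. Hence
$$\mathrm{Fr}_\Lambda=\mu^{tC_p}a^{tC_p}\Delta_\Lambda\simeq\mu^{tC_p}(e^{tC_p})^{-1}\Delta_K\circ\varepsilon. \qquad ∎$$

### The free periodic ring

Let $F$ be a number field and $O=\mathcal O_F[1/N]$, where $N$ is divisible by the discriminant. Then $O$ is étale over ℤ. Let $\mathbb S_O$ be its étale lift to the sphere, given by (F5). Define
$$L=L_O=\big(\mathbb S_O\otimes\mathrm{Free}_{E_\infty}(S^2)\big)[x^{-1}],$$
where $x\in\pi_2$ is the tautological class. By (F5) and the universal properties of free algebras and localizations, every $E_\infty$-ring $C$ satisfies
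$$\pi_0\mathrm{Map}_{E_\infty}(L,C)=\mathrm{Hom}(O,\pi_0C)\times\{y\in\pi_2C:\ y\text{ is invertible in }\pi_*C\}. \tag{3}$$

In particular there is a map $L\to O[\beta^{\pm1}]$ with $x\mapsto\beta$. It is a rational equivalence, because the free rational $E_\infty$-ring on an even class has polynomial homotopy. Note also that $L_O[1/N']=L_{O[1/N']}$.

**Lemma 4.3.** *Every $E_\infty$-map $L\to K^{tC_p}$ factors up to homotopy through $c:W\to K^{tC_p}$.*

*Proof.* The right side of (3) depends only on the ring $\pi_{\mathrm{even}}C$. By Lemma 3.2(1), $c$ is an isomorphism on this ring. ∎

**Proposition 4.4.** *Let $\Lambda=K\oplus I$ be as in Lemma 4.2, with $d=\dim_K\Lambda<\infty$. Suppose given $E_\infty$-maps*
$$f:R\to\Lambda,\qquad g:R\to L,\qquad\lambda:L\to K\qquad\text{with}\qquad\varepsilon f\simeq\lambda g.$$
*Let $T=THH(R)$, and let $M\in\mathrm{Mod}_T(\mathrm{CycSp})$ be dualizable. Assume that the underlying $L$-module of $M\otimes_TL$ is free of rank $r$. Then $H=M\otimes_T\Lambda$ satisfies*
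$$\dim_KH^{(n)}\ge nrd\qquad\text{for all }n\ge1.$$

*Proof.* By Lemma 4.3, choose $\rho:L\to W$ with $c\rho\simeq\mathrm{Fr}_K\circ\lambda$. Consider the composite
$$\psi':T\to R\xrightarrow{g}L\xrightarrow{\rho}W\xrightarrow{c}K^{tC_p}\xrightarrow{i^{tC_p}}E=\Lambda^{tC_p}.$$
Give $R$, $L$ and $W$ the trivial action. Then each arrow is an equivariant $E_\infty$-map.

Let $\psi$ be the map (2). By (F4) and Lemma 4.2,
$$\psi|_R\simeq\mathrm{Fr}_\Lambda\circ f\simeq i^{tC_p}\,\mathrm{Fr}_K\,\varepsilon f\simeq i^{tC_p}\,\mathrm{Fr}_K\,\lambda g\simeq i^{tC_p}c\rho g=\psi'|_R .$$
So $\psi\simeq\psi'$ by (F3). Consequently
$$M\otimes_{T,\psi}E\simeq(M\otimes_TL)\otimes_LE$$
is a free $E$-module of rank $r$. By Lemma 4.1 it is a retract of $H^{tC_p}$.

Restrict scalars along $i^{tC_p}c:W\to E$. The action on $\Lambda$ is trivial, so $\dim_W\Lambda^{t\mathbb T}=d$. Applying Lemma 3.2(1) to both $H$ and $\Lambda$ gives
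$$2\dim_WH^{t\mathbb T}=\dim_WH^{tC_p}\ge r\dim_WE=2rd.$$
Finally, $H$ is perfect over $\Lambda$, so $\dim_KH<\infty$. Lemma 3.2(2) gives the result. ∎

## 5. Proof of the main theorems

### Artinian bases

**Proposition 5.1.** *In the setting of Theorem 2.2, suppose that $\Lambda=P\oplus I$. Here $P=F[\beta^{\pm1}]$ for a number field $F$, the homogeneous ideal $I$ is nilpotent, and $d=\dim_P\Lambda<\infty$. Then $H$ is a free $\Lambda$-module of finite rank, and every $\partial_n$ is zero on homotopy groups.*

*Proof.* Let $\varepsilon:\Lambda\to P$ be the projection. Fix $\nu$ with $I^\nu=0$, and put $r=\dim_P(H\otimes_\Lambda P)$.

*Step 1: spreading out.* Choose a homogeneous $P$-basis of $I$. For sufficiently divisible $N$, its structure constants lie in $O[\beta^{\pm1}]$, where $O=\mathcal O_F[1/N]$. This gives a subalgebra
$$\Lambda_O=O[\beta^{\pm1}]\oplus I_O\subset\Lambda,$$
free of rank $d$ over $O[\beta^{\pm1}]$, with $I_O^\nu=0$. Let $\lambda:L_O\to O[\beta^{\pm1}]$ be the map with $x\mapsto\beta$.

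As $N$ grows by divisibility, we have
$$\operatorname{colim}\Lambda_O=\Lambda,\qquad\operatorname{colim}L_O\xrightarrow[\ \lambda\ ]{\sim}\operatorname{colim}O[\beta^{\pm1}]=P.$$
The ring $R$ is compact. After enlarging $N$, the map $f$ therefore lifts to $f_O:R\to\Lambda_O$, and $\varepsilon f$ lifts to $g:R\to L_O$. The maps $\varepsilon f_O$ and $\lambda g$ become homotopic over $P$. By compactness again, they are homotopic over $O[\beta^{\pm1}]$ after a further enlargement.

The perfect $L_O$-module $M\otimes_TL_O$ has rationalization $H\otimes_\Lambda P$, which is free of rank $r$. Clearing denominators in a basis gives a rational equivalence from a free $L_O$-module of rank $r$ to $M\otimes_TL_O$. Its cofibre is compact and rationally zero, so the identity of the cofibre is killed by a positive integer. After inverting that integer, $M\otimes_TL_O$ is free of rank $r$. We now fix $N$.

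*Step 2: the lower bound.* Fix $n\ge1$ and put $H_O=M\otimes_T\Lambda_O$. The module $H_O^{(n)}$ is perfect over $O[\beta^{\pm1}]$. So its $\pi_0$ and $\pi_1$ are finitely generated $O$-modules.

Choose a maximal ideal of $O$ at which both modules are locally free and whose residue field $\kappa$ has characteristic $p\ge\nu$. Only finitely many maximal ideals are excluded. With $K=\kappa[\beta^{\pm1}]$, base change gives
$$\dim_PH^{(n)}=\dim_K(H_O\otimes_O\kappa)^{(n)}.$$
By Step 1, Proposition 4.4 applies to the algebra $\Lambda_O\otimes_O\kappa$. Therefore
$$\dim_PH^{(n)}\ge nrd. \tag{4}$$

*Step 3: the upper bound.* Refine the $I$-adic filtration to a chain of homogeneous ideals
$$\Lambda=J_0\supset J_1=I\supset\dots\supset J_d=0$$
whose successive quotients are shifts of the $\Lambda$-module $P$. Tensoring with $H$ gives
$$\dim_P(H\otimes_\Lambda I)\le r(d-1),\qquad\dim_PH\le rd .$$
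By the second sequence in (1),
$$\dim_PH^{(n+1)}\le\dim_PH^{(n)}+\dim_PH,$$
with equality exactly when $\partial_n$ is zero on homotopy groups. Comparing with (4) gives $\dim_PH^{(n)}=nrd$ for all $n$. So every $\partial_n$ is zero on homotopy groups.

*Step 4: freeness.* Since $\dim_PH=rd$, the long exact sequence of
$$H\otimes_\Lambda I\to H\to H\otimes_\Lambda P$$
has zero boundary maps. So a basis of $\pi_*(H\otimes_\Lambda P)$ lifts to $\pi_*H$. The lifts define a map from a free $\Lambda$-module of rank $r$ to $H$, whose cofibre $C$ satisfies $C\otimes_\Lambda P=0$. Tensoring $C$ with the chain $J_\bullet$ shows that $C=0$. ∎

### Proof of Theorem 2.2 and Theorem B

Since $R$ is compact, $f$ factors through a finitely generated graded ℚ-subalgebra of $\Lambda$. The conclusion is preserved by base change. So we may assume that $\Lambda$ is finitely generated. Then $\Lambda$ is noetherian and $\pi_*H$ is finitely generated.

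By Lemma 3.1, it suffices to show that $\pi_*H$ is projective and that every $\partial_n$ is zero on homotopy groups. Both statements can be checked after the free extension $\Lambda\to\Lambda[\beta^{\pm1}]$, with $\beta$ a new variable. So we may also assume that $\Lambda$ contains a unit $\beta$ of degree 2.

Now $\Lambda$ is generated by $\beta^{\pm1}$ and finitely many elements of degrees 0 and 1. Hence $\Lambda_0$ is a finitely generated commutative ℚ-algebra, and each $\Lambda_j$ is a finite $\Lambda_0$-module.

Let $\mathfrak m\subset\Lambda_0$ be a maximal ideal. Its residue field $F$ is a number field. Put $Q_s=\Lambda/\mathfrak m^s\Lambda$. By Hensel's lemma, $\Lambda_0/\mathfrak m^s$ contains a copy of $F$ that maps isomorphically to the residue field. Odd elements square to zero, so $\mathfrak m$ and the odd elements generate a nilpotent ideal $I\subset Q_s$. We have $Q_s=F[\beta^{\pm1}]\oplus I$. Thus Proposition 5.1 applies to every $Q_s$.

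In particular, each $H\otimes_\Lambda Q_s$ is finite free. The transition maps in $s$ are base change maps, so they are surjective on homotopy groups. By Nakayama's lemma we can choose compatible bases.

Let $\widehat\Lambda_0$ be the $\mathfrak m$-adic completion of $\Lambda_0$, and put $\widehat\Lambda=\Lambda\otimes_{\Lambda_0}\widehat\Lambda_0=\lim_sQ_s$. Since completion is flat and $H$ is perfect,
$$\pi_*H\otimes_{\Lambda_0}\widehat\Lambda_0=\pi_*(H\otimes_\Lambda\widehat\Lambda)=\lim_s\pi_*(H\otimes_\Lambda Q_s). \tag{5}$$
The compatible bases show that this is a free $\widehat\Lambda$-module.

Choose a surjection from a finite free graded $\Lambda$-module onto $\pi_*H$, with kernel $Z$. The degree zero part of $\mathrm{Ext}^1_\Lambda(\pi_*H,Z)$ is a finite $\Lambda_0$-module, and its formation commutes with flat base change. By (5), its completion at every maximal ideal vanishes. So it is zero, the surjection splits, and $\pi_*H$ is projective.

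By (5) and Krull's intersection theorem, the map
$$\pi_*H\to\prod_{\mathfrak m,\,s}\pi_*(H\otimes_\Lambda\Lambda/\mathfrak m^s\Lambda)$$
is injective. For $y\in\pi_*H^{(n)}$, naturality and Proposition 5.1 show that $\partial_ny$ maps to zero in every factor. Hence $\partial_ny=0$. This proves Theorem 2.2, and with it Theorem B. ∎

### Proof of Theorem A

A ℤ/2-graded dg category over $k$ is the same as a ℤ-graded dg category over $\Lambda=k[\beta^{\pm1}]$. Smoothness and properness correspond under this identification. The complex $C(\mathcal A)$ corresponds to $H=HH(\mathcal A/\Lambda)$.

The Connes operator encodes the circle action, and negative cyclic homology is its homotopy fixed points [Ho]. Thus $HC^-(\mathcal A)=\pi_0H^{h\mathbb T}\oplus\pi_1H^{h\mathbb T}$, with $u=\beta t$. By Theorem B the action is trivial, so $\pi_iH^{h\mathbb T}\cong(\pi_iH)[[u]]$. ∎

## 6. Proof of the corollaries

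### Corollary C

Write $HH(X)=HH(X/\Lambda)$ and $H=\mathrm{Hom}_\Lambda(HH(X),HH(Y))$. The bivariant groups are
$$HH^m(X,Y)=\pi_{-m}H,\qquad HC^m(X,Y)=\pi_{-m}H^{h\mathbb T},\qquad HP^m(X,Y)=\pi_{-m}H^{t\mathbb T},$$
and $S$ is multiplication by $t$. Over an ordinary ring, these are the groups that [Ta] represents in the category of motives.

By duality, $H\simeq HH(X^\vee\otimes Y)$. This has trivial action by Theorem B, and part (1) follows. In particular, $HC^m(X,Y)$ injects into $HP^m(X,Y)$.

For part (2), it remains to show that vanishing in $HH^m$ implies vanishing in $HC^m$. Regard the morphism as a map $\mathbf 1\to Z=\Sigma^mX^\vee\otimes Y$, and let $Z'$ be its cofibre. Both $Z$ and $Z'$ are dualizable, so Theorem B applies to them. If the Hochschild class vanishes, then $\pi_*HH(Z)\to\pi_*HH(Z')$ is injective.

Consider the map
$$\gamma:\pi_*HH(Z)^{h\mathbb T}\to\pi_*HH(Z')^{h\mathbb T}.$$
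Both sides are $t$-torsion-free and $t$-adically separated. Modulo $t$, the map $\gamma$ is the injection above. So if $\gamma(y)=0$, then $y=ty'$ with $\gamma(y')=0$. Iterating gives $y=0$, so $\gamma$ is injective. The cyclic class of our morphism lies in $\ker\gamma$, so it vanishes. ∎

### Corollary D

We first recall that $R$ maps to $P=k[\beta^{\pm1}]$ for some field $k$ of characteristic zero. This is the height zero case of the chromatic Nullstellensatz [BSY]. Here is a direct argument.

Start with the nonzero ring $R\otimes\mathbb Q[\beta^{\pm1}]$. Let $C$ be a nonzero $E_\infty$-algebra over it, and let $y\in\pi_*C$.

- If $y$ has degree 0, then $C[y^{-1}]$ or $C\otimes_{\mathbb Q[y]}\mathbb Q$ is nonzero.
- If $y$ has odd degree, then $C\otimes_{\mathbb Q[y]}\mathbb Q$ is nonzero. Indeed, the free algebra $\mathbb Q[y]$ is exterior, so as a module over itself it is an extension of two shifts of ℚ.

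A filtered colimit of nonzero rings is nonzero. Transfinite iteration therefore produces an algebra $C$ with $\pi_0C=k$ a field and with no odd homotopy. Choosing a transcendence basis of $k$ and applying (F5) gives a map $k\to C$. It extends to an equivalence $k[\beta^{\pm1}]\simeq C$.

We now follow Ramzi's argument [R, §2], with Theorem B in place of Mathew's theorem. Suppose that $\mathrm{Mot}_R$ is compactly generated. Then the motive of $R[z]=R\otimes\Sigma^\infty_+\mathbb N$ is a filtered colimit of compact motives $X_j$. These are dualizable by [E2]. Hence
$$HH(P[z]/P)=\operatorname{colim}_jHH((X_j)_P/P),$$
and every term has trivial action by Theorem B.

The weight one summand of $HH(P[z]/P)$ is $P\otimes\Sigma^\infty_+\mathbb T$. It is compact among $P$-modules with $\mathbb T$-action, so it is a retract of one of the terms. But the Connes operator is nonzero on its homotopy groups, whereas it vanishes for a trivial action. This is a contradiction. ∎
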